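\documentclass[a4paper]{amsart}

\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}

\newcommand{\BQ}{\mathbb{Q}} \newcommand{\BZ}{\mathbb{Z}} \newcommand{\BN}{\mathbb{N}}
\newcommand{\CB}{\mathcal{B}} \newcommand{\cD}{\mathcal{D}} \newcommand{\CG}{\mathcal{G}}
\newcommand{\CN}{\mathcal{N}} \newcommand{\CO}{\mathcal{O}} \newcommand{\CS}{\mathcal{S}}
\newcommand{\CZ}{\mathcal{Z}} \newcommand{\fs}{\mathfrak{s}}
\newcommand{\Gal}{\mathrm{Gal}} \newcommand{\GL}{\mathrm{GL}} \newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}} \newcommand{\Ind}{\mathrm{Ind}} \newcommand{\Res}{\mathrm{Res}}
\newcommand{\Br}{\mathrm{Br}} \newcommand{\Frob}{\mathrm{Frob}} \newcommand{\ur}{\mathrm{ur}}
\newcommand{\res}{\mathrm{res}} \newcommand{\cores}{\mathrm{cores}}
\newcommand{\Sha}{\mathrm{III}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section] \newtheorem{cor}[thm]{Corollary}
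\newtheorem{lem}[thm]{Lemma} \newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Modular units and the Galois cohomology of modular Jacobian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the subgroup generated by symbols of modular units in the second \'etale cohomology of a modular curve over the maximal abelian extension of $\BQ$. With $\BQ_p/\BZ_p$-coefficients, it contains every class which is unramified outside $p$. In particular, every element of the Tate--Shafarevich group of a modular Jacobian becomes, on a congruence cover, a product of cyclic algebras of modular units. There is no restriction on the level or on the prime $p$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k=\BQ^{\mathrm{ab}}$ and let $\Gamma\subseteq\SL_2(\BZ)$ be a congruence subgroup. Denote by $Y$ the open modular curve of level $\Gamma$ over $k$, by $X$ its compactification and by $J$ the Jacobian of $X$. The cusps are $k$-rational, and by the theorem of Manin--Drinfeld their differences generate a finite subgroup of $J(k)$. A basic problem is to decide how much of the arithmetic of $J$ comes from the cusps, or equivalently from the group $\CO(Y)^\times$ of modular units. For torsion points the following is known.
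\begin{itemize}
\item The rational torsion of $J_0(N)$ is cuspidal for prime $N$ (see \cite{M}), and away from $6$ for square-free $N$ (see \cite{Oh}).
\item For odd $N$ and away from $6N$, the cuspidal subgroup of $J_0(N)$ and the torsion over the field of the cusps have the same support in the Hecke algebra, namely the maximal Eisenstein ideals (see \cite{Ren}).
\item The rational torsion of $J_0(N)$ and of $J_1(N)$ is cuspidal for every $N$ (see \cite{NNWZZ}, which also has results over cyclotomic fields).
\end{itemize}

These are statements about cohomology in degree one. Indeed, a torsion point is cuspidal exactly when its class in $H^1(Y_{\bar\BQ},\BQ/\BZ(1))$ comes from $\CO(Y)^\times\otimes\BQ/\BZ$. The points of infinite order and the Tate--Shafarevich group appear in degree two, and they are not confined to the Eisenstein ideals. We will show that modular units account for them as well.

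Fix a prime $p$ and put $H(Y)=H^2_{\text{\'et}}(Y,\BQ_p/\BZ_p(2))$. Call a class \emph{unramified} if it vanishes on $Y_{k_w}$ for every finite place $w\nmid p$ of $k$, and denote by $H_\ur(Y)$ the group of such classes. Let $\pi:Y'\to Y$ be the cover attached to a congruence subgroup of $\Gamma$, and let $u,v\in\CO(Y')^\times$. The cup product of their Kummer classes modulo $p^n$ gives an element $\{u,v\}_n\in H(Y')$. Let $\CS(Y)\subseteq H(Y)$ be generated by all the traces $\pi_*\{u,v\}_n$. Let $\CS_0(Y)\subseteq\CS(Y)$ be generated by the $\{u,a\}_n$ with $u\in\CO(Y)^\times$ and $a\in k^\times$.

\begin{thm}\label{main}
For every congruence subgroup $\Gamma$ and every prime $p$, we have
\[\CS(Y)=H_\ur(Y)+\CS_0(Y).\]
In particular, every unramified class is a sum of traces of symbols of modular units.
\end{thm}

The essential case concerns the Jacobian. Let $H^1_\ur(k,J[p^\infty](1))$ be the group of classes which vanish over $k_w$ for all finite $w\nmid p$. Let $\CB\subseteq K_2(X)\otimes\BQ$ be the subspace constructed by Beilinson from modular units (see \S2.2).

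\begin{thm}\label{main2}
The image of $\CB$ under the Chern class map $K_2(X)\otimes\BQ\to H^1(k,J[p^\infty](1))$ is exactly $H^1_\ur(k,J[p^\infty](1))$.
\end{thm}

Since $k$ contains all roots of unity, we may fix a compatible system of them and drop the Tate twists. Recall that $H^1(k,J)=\Br(X)$.

\begin{cor}\label{cor}
For every congruence subgroup $\Gamma$ the following hold.
\begin{enumerate}
\item The Selmer group $\mathrm{Sel}_{p^\infty}(J/k)$, and hence $J(k)\otimes\BQ_p/\BZ_p$, is contained in $\CS(Y)$.
\item Every element of $\Sha(J/k)\subseteq\Br(X)$ becomes, on some congruence cover $Y'$, the class of a tensor product of cyclic algebras $(u_i,v_i)_{n_i}$ with $u_i,v_i\in\CO(Y')^\times$.
\end{enumerate}
\end{cor}

The closest earlier result is the theorem of Kato \cite{K}. Over a cyclotomic $\BZ_p$-extension, his symbols generate the Iwasawa cohomology up to a torsion module. At that level they can miss classes with torsion coefficients, because the second cohomology need not vanish. The content of Theorem~\ref{main2} is that this obstruction disappears over $k$. In this respect it is an analogue for $\GL_2$ of the vanishing of the class group of the maximal real subfield of $k$ (see \cite{Gr}, \cite{Ku}). Derived classes of an Euler system are known to generate Selmer or Tate--Shafarevich groups in several situations, under hypotheses on the Galois image or on the reduction type (see \cite{Ko}, \cite{MR}, \cite{CW}). Our theorems include $p=2$, the Eisenstein primes, CM factors and arbitrary reduction at $p$, and they use no main conjecture.

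The divisible coefficients are essential to our proof. We do not claim that a class of order $p$ is a sum of symbols $\{u,v\}_1$, and we give no bound for the level of the cover $Y'$.

The proof has two steps. After recalling the work of Beilinson and Kato in \S2, we set up in \S3 a Galois cohomology in which ramification is allowed at sequences of auxiliary primes whose Frobenius elements tend to the identity. In \S4 we show that every unramified torsion class lifts to characteristic zero in this cohomology. In \S5 we show that all classes in characteristic zero are spanned by leading coefficients of Kato's elements. The theorems are deduced in the last section.

Several of the tools are borrowed. The ultrafilter formalism for auxiliary primes follows Sweeting \cite{Sw}. Primes with trivial Frobenius were used by Hamblen--Ramakrishna \cite{HR} and Fakhruddin--Khare--Patrikis \cite{FKP} to lift Galois representations with small residual image. The leading coefficients of \S5 are a form of Kolyvagin's derivatives, in the higher order version of Darmon \cite{D}.
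\\

\textbf{Notations}: For a field $K$ we write $G_K$ for its absolute Galois group. For a place $w\mid\ell$ of $k$, the field $k_w=\BQ_\ell^{\mathrm{ab}}$ is the union of the completions of the number fields in $k$. If $S$ is a finite set of primes and $L$ is a number field, then $G_{L,S}$ is the Galois group of the maximal extension of $L$ unramified outside $S$ and $\infty$. We put $G_S=G_{\BQ,S}$, and $\Sha^i(G_{L,S},-)$ denotes the classes which are locally trivial above $S$ and $\infty$. For a $p$-adic representation $V$ with coefficient field $F$ we put $V^*=\Hom_F(V,F(1))$. For a lattice $T$ we put $T^\vee=\Hom(T,\mu_{p^\infty})$.

\section{Preliminaries}

\textbf{2.1. }Put $A=J[p^\infty](1)$, and let $\cD$ be the group of cuspidal divisors of degree zero. Taking residues gives an exact sequence
\[0\to A\to H^1(Y_{\bar\BQ},\BQ_p/\BZ_p(2))\to\cD\otimes\mu_{p^\infty}\to0.\]
The divisors of modular units have finite index in $\cD$. Hence every element of $\cD\otimes\mu_{p^\infty}$ lifts to a $G_k$-invariant class. Let $K$ be $k$ or $k_w$. Since $K$ has cohomological dimension one and $Y$ is an affine curve, the Hochschild--Serre spectral sequence gives an exact sequence
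\begin{align}\label{residue}
0\to H^1(K,A)\to H^2(Y_K,\BQ_p/\BZ_p(2))\to\cD\otimes K^\times\otimes\BQ_p/\BZ_p.
\end{align}
The last map sends $\{u,a\}_n$ to $\pm\,\mathrm{div}(u)\otimes a\otimes p^{-n}$. We regard $H^1(k,A)$ as a subgroup of $H(Y)$.

\begin{lem}\label{boundary}
We have $H_\ur(Y)\subseteq H^1_\ur(k,A)+\CS_0(Y)$.
\end{lem}
\begin{proof}
Let $R\subseteq k^\times\otimes\BQ_p/\BZ_p$ consist of the elements which vanish over every $k_w$ with $w\nmid p$. The units of such a $k_w$ are $p$-divisible, so this is a condition on valuations only.

We claim that $R$ is divisible. Let $a\otimes p^{-n}\in R$. In some cyclotomic field $L\supseteq\mu_p$, the prime-to-$p$ part of the ideal $(a)$ is of the form $\mathfrak a^{p^n}$. After multiplying $a$ by a $p^n$-th power, we may assume that $\mathfrak a$ is a prime above an odd rational prime $q$ which splits completely in $L$. Its ramification index in $L(\mu_q)$ is $q-1$, which is divisible by $p$. So $a\otimes p^{-n-1}\in R$, which proves the claim.

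The residue of a class $\alpha\in H_\ur(Y)$ lies in $\cD\otimes R$. By the claim it can be written as $\sum\mathrm{div}(u_i)\otimes r_i$ with $u_i\in\CO(Y)^\times$ and $r_i\in R$. The corresponding element of $\CS_0(Y)$ is unramified. Subtracting it from $\alpha$ leaves an unramified class with zero residue, which lies in $H^1_\ur(k,A)$ by (\ref{residue}).
\end{proof}

\textbf{2.2. }Beilinson's space $\CB$ is spanned by the traces $\pi_*b$, where $\pi:Y'\to Y$ is a congruence cover and $b$ is a $\BQ$-linear combination of symbols of units on $Y'$ whose tame symbols vanish. An element of $\CB$ is defined over some cyclotomic field $L$. It has a Chern class in $H^1(L,V_pJ(1))$, and hence an image in $H^1(k,A)$. We denote by
\[\CZ\subseteq H^1(k,A)\]
the image of $\CB$. It is also the image of $\CB\otimes\BQ_p$.

\begin{lem}\label{easy}
We have $\CS(Y)=\CZ+\CS_0(Y)$ and $\CZ\subseteq H^1_\ur(k,A)$.
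\end{lem}
\begin{proof}
The first assertion is Bloch's trick. By Weil reciprocity, the tame symbols of $\{u,v\}$ at the cusps of $Y'$ have product one. So by the theorem of Manin--Drinfeld they can be cancelled by a $\BQ$-linear combination of symbols $\{u',a\}$ with $u'\in\CO(Y')^\times$ and $a\in k^\times$. Moreover $\pi_*\{u',a\}=\{\pi_*u',a\}$.

By Theorem 1.1.2(iii) of \cite{SS}, the elements of $\CB$ extend to regular proper models over rings of integers. Hence, by proper base change, their Chern classes at a place $w\nmid p$ of $L$ come from $H^2(\mathcal X_w,\BQ_p(2))$, where $\mathcal X_w$ is the special fibre. This group is zero, because all Frobenius weights on the geometric cohomology of $\mathcal X_w$ with coefficients in $\BQ_p(2)$ are negative.
\end{proof}

It therefore remains to prove that $H^1_\ur(k,A)\subseteq\CZ$. We may assume that $J\neq0$.
\\

\textbf{2.3. }Let $f$ be a newform of weight two, of level $N_f$ and any character, together with a prime above $p$ of its coefficient field. Denote by $F$ the completion at this prime and by $\CO$ its ring of integers. Let $V_f$ be the corresponding direct summand of $H^1(X_1(N_f)_{\bar\BQ},\BQ_p(2))$. It is two-dimensional, odd and absolutely irreducible over $F$. As a $\BQ_p[G_\BQ]$-module it is simple, with endomorphism ring $F$ (see \cite{Ri}).

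For $s\in\BZ_p$, let $\kappa_s$ be the $s$-th power of the projection of the cyclotomic character to $1+2p\BZ_p$. The next theorem collects results of Kato (see \cite{K}, (8.1.3), Proposition 8.12, Theorems 12.4--12.6 and Example 13.3).

\begin{thm}[Kato]\label{kato}
There are a stable $\CO$-lattice $T_f\subseteq V_f$, a finite set $\Sigma_f$ of primes containing those dividing $pN_f$, and classes $z_{mp^i}\in H^1(\BQ(\mu_{mp^i}),T_f)$, for $i\geq1$ and $m$ prime to $\Sigma_f$, with the following properties.
\begin{enumerate}
\item They are unramified outside $p$, and they are projections to $V_f$ of Chern classes of traces of symbols of modular units.
\item They are compatible under corestriction as $i$ varies. For a prime $\ell\nmid m$ outside $\Sigma_f$, the corestriction of $z_{\ell mp^i}$ is obtained from $z_{mp^i}$ by applying the polynomial $\det(1-t\,\Frob_\ell^{-1}\mid V_f^*)$ at $t=\Frob_\ell^{-1}\in\Gal(\BQ(\mu_{mp^i})/\BQ)$.
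\item For all but finitely many $s$, we have $H^2(G_{\Sigma_f},V_f(\kappa_s))=0$, and $H^1(G_{\Sigma_f},V_f(\kappa_s))$ is a line spanned by the twist of $(z_{p^i})_i$ by $\kappa_s$.
\end{enumerate}
\end{thm}

In what follows, $L=\BQ(\mu_M)$ with $M\geq3$ divisible by the level of $\Gamma$. Let $X(M)$ be the curve of full level $M$ over $\BQ$, whose field of constants is $L$. Its quotient by $\Gamma$ is a model of $X$ over $L$, and we always use this model.

\begin{lem}\label{transport}
The $G_\BQ$-module $\Ind_L^\BQ V_pJ(1)$ is a direct sum of modules $V_f$. Let $\theta:V_f\to V_pJ(1)$ be any $\BQ_p$-linear $G_L$-equivariant map. Then the induced map to $H^1(k,A)$ sends every Galois conjugate of every $z_{mp^i}$ into $\CZ$.
\end{lem}
\begin{proof}
The induced module is a direct summand of $H^1(X(M)_{\bar\BQ},\BQ_p(2))$. Over $\bar\BQ_p$, the direct limit of these groups over all levels is $\bigoplus_\Pi\Pi\otimes\rho_\Pi$. Here the $\Pi$ are pairwise non-isomorphic irreducible representations of $\GL_2$ of the finite ad\`eles. The $\rho_\Pi$ are the representations of the weight two newforms, and they too are irreducible and pairwise non-isomorphic (see \cite{C}). This gives the first assertion.

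By the density theorem, it also shows that every $G_\BQ$-equivariant map between the cohomology groups of two complete modular curves over $\BQ$ is a $\BQ_p$-linear combination of Hecke correspondences. This applies to the map $V_f\to\Ind_L^\BQ V_pJ(1)$ adjoint to $\theta$. By Manin--Drinfeld, the projection from the cohomology of the open curve to $V_f$ is such a combination as well.

Now the span of the symbols of modular units of all levels over $\BQ(\mu_{mp^i})$ is stable under the adelic group and under Galois conjugation. At a given level its invariants are spanned by traces. So the classes in question are cuspidal projections of $\BQ_p$-linear combinations of traces of symbols. The symbols $\{u,a\}$ with $a$ constant have zero cuspidal projection. Hence, by Bloch's trick, our classes come from $\CB\otimes\BQ_p$.
\end{proof}

\textbf{2.4. }There are only countably many $f$ and countably many primes. So we can \textbf{fix} $s\in\BZ_p\setminus\BQ$ such that, with $\kappa=\kappa_s$ and for every $f$, assertion (3) of Theorem~\ref{kato} holds and
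\[H^i(\BQ_\ell,V_f(\kappa))=0\qquad\text{for all $i$ and all }\ell\neq p.\]
Then (3) remains true when $\Sigma_f$ is replaced by any larger finite set. The character $\kappa$ is trivial on $G_k$, so twisting by it changes neither $H^1_\ur(k,A)$ nor $\CZ$. We put
\[T=T_pJ(1)(\kappa),\qquad W=\Ind_L^\BQ(T\otimes\BQ_p),\]
and from now on we let $G_L$ act on $A$ through the identification $A=T\otimes\BQ_p/\BZ_p$.

Let $B=\Res_{L/\BQ}J$ and $\Omega=\BQ(B[p^\infty])$. The field $\Omega$ contains $L(\mu_{p^\infty})$. By a theorem of Bogomolov \cite{B}, the group $\Gal(\Omega/L)$ contains an element which acts on $T_pB$ as a scalar $\lambda\in1+2p\BZ_p$ with $\lambda\neq1$. This element is central in $\Gal(\Omega/\BQ)$, and
\begin{align}\label{scalar}
\text{it acts on $W$ by $\lambda^{3+2s}$ and on $W^*$ by $\lambda^{-1-2s}$.}
\end{align}
Since $s\notin\BQ$, these two scalars differ from $1$ and from each other.

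Let $V=V_f(\kappa)$ and $T_V=T_f(\kappa)$. Let $R$ be an $\CO$-algebra of finite cardinality, let $m$ be square-free and prime to $\Sigma_f$, and let $\Psi:\Gal(\BQ(\mu_m)/\BQ)\to R^\times$ be a character. For $i$ large, the corestriction of $z_{mp^i}\otimes1$ is a class
\[z_m(\Psi)\in H^1(\BQ,T_V\otimes_\CO R(\Psi)).\]
It is independent of $i$, compatible with change of $R$, and unramified outside $\Sigma_f$ and $m$. If $\ell\mid m$ and $\Psi$ is unramified at $\ell$, then
\begin{align}\label{norm}
z_m(\Psi)=P_\ell(\Psi(\Frob_\ell))\cdot z_{m/\ell}(\Psi),\qquad P_\ell(t)=\det(1-t\,\Frob_\ell^{-1}\mid V^*).
\end{align}
We denote by $z$ the generator of $H^1(G_{\Sigma_f},V)$ given by the classes $z_1(1)$.

\section{Cohomology with auxiliary primes}

\textbf{3.1. }Fix $L$. Fix also a finite set $S$ which contains the primes ramified in $\Omega$, and the sets $\Sigma_f$ of all the summands $V_f(\kappa)$ of $W$. Choose a non-principal ultrafilter on $\BN$. The words ``almost all $n$'' and all limits in $n$ refer to it.

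Let $\CG$ be the group of all sequences in $G_\BQ$. Taking the limit is a homomorphism $\CG\to G_\BQ$, through which $\CG$ acts on our Galois modules. Let $\CN\subseteq\CG$ be the inverse image of $G_\Omega$.

\begin{defn}
An \textbf{auxiliary prime} is a sequence $q=(q_n)$ of primes outside $S$, together with a choice, in a decomposition group at each $q_n$, of a Frobenius element and of a lift of a generator of tame inertia. These choices define elements $\phi_q,\sigma_q\in\CG$. We call $q$ \textbf{trivial} if $\phi_q\in\CN$.
\end{defn}

In a finite set $Q$ of auxiliary primes, we require the $n$-th terms to be distinct for almost all $n$. They form a set $Q_n$. For a finite $G_S$-module $D$ of $p$-power order, let $H^i_Q(D)$ be the ultraproduct of the groups $H^i(G_{S\cup Q_n},D)$. There is an exact localization sequence
\begin{align}\label{gysin}
0\to H^1(G_S,D)\to H^1(G_{S\cup Q_n},D)\to\bigoplus_{q\in Q}D(-1)^{\Frob_{q_n}}\to H^2(G_S,D)\to\cdots.
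\end{align}
It shows that these groups have bounded order, so $H^i_Q(D)$ is finite. The same definition and conclusion apply to a sequence of $G_{S\cup Q_n}$-modules of bounded order whose simple constituents are taken from a fixed finite list of $G_S$-modules.

For a lattice $U$ we put
\[H^i_Q(U)=\varprojlim_j H^i_Q(U/p^j),\qquad H^i_Q(U\otimes\BQ_p)=H^i_Q(U)\otimes\BQ_p.\]
Ultraproducts are exact, and so are inverse limits of finite groups. Hence the usual long exact sequences hold for these groups.

A class $x\in H^1_Q(U)$ can be represented by cocycles $x_n:G_{S\cup Q_n}\to U/p^{j_n}$ with $j_n\to\infty$. The rule $(g_n)\mapsto\lim x_n(g_n)$ defines a cocycle $\CG\to U$, which we also denote by $x$. If it is the coboundary of $v\in U$, then for each $j$ the cocycle $x_n$ is the coboundary of $v$ modulo $p^j$ for almost all $n$. So $H^1_Q(U)$ embeds in the abstract group cohomology $H^1(\CG,U)$. For a trivial prime $q$, the values $x(\phi_q)$ and $x(\sigma_q)$ depend only on the class $x$.
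\\

\textbf{3.2. }In the rest of this section $V=V_f(\kappa)$ is a summand of $W$. We write $\langle\ ,\ \rangle$ for the pairing $V\times V^*\to F(1)$.

\begin{lem}\label{duality}
Let $Q$ be a finite set of trivial primes, and let $q,q'$ be distinct trivial primes.
\begin{enumerate}
\item The map $x\mapsto(x(\sigma_\ell))_{\ell\in Q}$ gives an exact sequence $0\to Fz\to H^1_Q(V)\to V^Q\to0$.
\item The group $H^1_Q(V)$ does not change if we add to $Q$ auxiliary primes $r$ such that $\phi_r$ fixes $\mu_{p^\infty}$ and has no eigenvalue $1$ on $V$.
\item If $v\in V^*$ and $\langle z(\phi_q),v\rangle=0$, then there is a class $y\in H^1_{\{q\}}(V^*)$ which is locally trivial at $S$ and has $y(\sigma_q)=v$.
\item For such a class $y$ and any $x\in H^1_{\{q'\}}(V)$, the values $\langle x(\phi_q),y(\sigma_q)\rangle$ and $\langle x(\sigma_{q'}),y(\phi_{q'})\rangle$ agree up to a unit.
\end{enumerate}
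\end{lem}
\begin{proof}
Assertions (1) and (2) follow from the limit of (\ref{gysin}), because $H^1(G_S,V)=Fz$ and $H^2(G_S,V)=0$.

Fix $j$ and put $D=T_V/p^j$. For almost all $n$, the decomposition group at $q_n$ acts trivially on $D$ and on $\mu_{p^j}$. Up to a unit, the local Tate pairing at $q_n$ is then
\[\langle x(\phi_q),y(\sigma_q)\rangle-\langle x(\sigma_q),y(\phi_q)\rangle.\]
So (4) is the statement that the local invariants of $x\cup y$ add up to zero.

For (3), consider the classes for the Cartier dual of $D$ which are unramified outside $S\cup\{q_n\}$ and locally trivial at $S$. By Poitou--Tate duality (see Theorem 2.3.4 of \cite{MR}), every element which annihilates the image of $H^1(G_S,D)$ at $q_n$ is the value on inertia of such a class. The cokernel of $H^1(G_S,T_V)\to H^1(G_S,D)$ embeds in the finite group $H^2(G_S,T_V)$. Hence a fixed non-zero multiple of $v$ has this annihilation property for every $j$ and almost all $n$. Passing to the limit gives $y$.
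\end{proof}

\begin{lem}\label{cheb}
Let $x_1,\dots,x_a\in H^1_Q(V)$ be linearly independent over $F$, and let $0\neq y\in H^1_Q(V^*)$. As $q'$ runs over the trivial primes distinct from those of $Q$, the vectors
\[(x_1(\phi_{q'}),\dots,x_a(\phi_{q'}),y(\phi_{q'}))\]
fill an open subgroup of $V^a\oplus V^*$.
\end{lem}
\begin{proof}
We may scale the classes to be integral. On $\CN$ they define a $\CG$-equivariant homomorphism to $V^a\oplus V^*$. Let $I$ be its image.

By (\ref{scalar}), the simple $\BQ_p[\CG]$-modules $V$ and $V^*$ are not isomorphic. Both have endomorphism ring $F$. So if $I$ did not span $V^a\oplus V^*$ over $\BQ_p$, then either $y$ or a non-trivial $F$-linear combination of the $x_i$ would vanish on $\CN$. That class would be inflated from $\CG/\CN=\Gal(\Omega/\BQ)$. But a central element of this group acts on $V$ and on $V^*$ by scalars different from $1$, so its cohomology with these coefficients is zero. This contradiction shows that $I$ spans. Hence the closure of $I$ is open.

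Let $v$ lie in this closure. For each $n$, take the largest $i_n\leq n$ with the following property: the $n$-th cocycles are defined modulo $p^{i_n}$, and they take the value $v$ modulo $p^{i_n}$ at some $g_n\in G_\BQ$ which fixes $B[p^{i_n}]$. Since $v$ is a limit of elements of $I$, we have $i_n\to\infty$. By the Chebotarev density theorem, we can take $g_n$ to be a Frobenius element at a prime $q'_n\notin S\cup Q_n$. Then $q'=(q'_n)$ is trivial and gives the vector $v$.
\end{proof}

\section{Lifting unramified classes to characteristic zero}

Let $x\in H^1_Q(W)$, and write $x=p^{-j}x'$ with $x'\in H^1_Q(\Ind_L^\BQ T)$. By Shapiro's lemma, the reduction of $x'$ modulo $p^j$ is a sequence of classes in $H^1(G_{L,S\cup Q_n},A[p^j])$. We denote their images in $H^1(k,A)$ by
\[\bar x_n\in H^1(k,A).\]
Up to equality for almost all $n$, this sequence depends only on $x$, and it is additive in $x$.

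\begin{prop}\label{lift}
Let $c\in H^1_\ur(k,A)$. For suitable $L$ and $S$, there are a finite set $Q$ of trivial primes and a class $x\in H^1_Q(W)$ such that $\bar x_n=c$ for almost all $n$.
\end{prop}
\begin{proof}
Choose $L$ and $S$ such that $c$ comes from a class in $H^1(G_{L,S},A)$, which we also call $c$. Let $\delta c\in H^2(G_{L,S},T)$ be its image under the connecting map. We will enlarge $L$ several times, and $S$ accordingly. At a prime which is added to $S$, both $T$ and $c$ are unramified. So $\delta c$ is locally trivial there, because a finite field has cohomological dimension one.

(a) \emph{We may assume that $\delta c\in\Sha^2(G_{L,S},T)$.} The field $L$ is totally complex. By hypothesis and compactness, after enlarging $L$ the class $c$ is locally trivial above the primes $\ell\neq p$ of the original set $S$.

Now let $w\mid p$. The Hodge--Tate--Sen weights of $(T\otimes\BQ_p)^*$ are not zero, since $s\notin\BZ$. So the inertia group at $w$ has only finitely many invariants in $T^\vee$. It follows that the norm map $H^0(L'_w,T^\vee)\to H^0(L_w,T^\vee)$ is zero for a sufficiently large unramified extension $L'_w/L_w$. By local duality, the restriction map $H^2(L_w,T)\to H^2(L'_w,T)$ is zero. Such local extensions are obtained by adjoining to $L$ roots of unity of order prime to $p$.

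(b) Let $I_L\subseteq\Sha^1(G_{L,S},T^\vee)$ consist of the classes which vanish on $G_\Omega$. \emph{We may assume that $\delta c$ is orthogonal to $I_L$ under the Poitou--Tate pairing.} By (\ref{scalar}), some power $p^b$ kills $H^1(\Gal(\Omega/L),T^\vee)$. Choose a prime $\ell\equiv1\pmod{p^b}$ outside $S$, and put $L'=L(\mu_\ell)$. The field attached to $L'$ is $\Omega'=\Omega(\mu_\ell)$, and restriction identifies $\Gal(\Omega'/L')$ with $\Gal(\Omega/L)$. So every $y'\in I_{L'}$ is the restriction of a class $y$ inflated from $\Gal(\Omega/L)$. Hence $\cores(y')=(\ell-1)y=0$. For any sufficiently large $S$ we then have
\[\langle\res(\delta c),y'\rangle=\langle\delta c,\cores(y')\rangle=0.\]
We replace $L$ by $L'$, and fix $S$ as in \S3.1.

(c) Put $U=\Ind_L^\BQ T$, and use Shapiro's lemma to work over $\BQ$. Since $\Omega$ is Galois over $\BQ$, the group $I_L$ becomes the group of classes in $\Sha^1(G_S,U^\vee)$ which vanish on $G_\Omega$. The group $\Sha^1(G_S,U^\vee)$ is finite, because $H^2(G_S,W)=0$. So there are $g_1,\dots,g_t\in G_\Omega$ such that each of its classes which vanishes at all the $g_i$ lies in $I_L$. By the Chebotarev density theorem, choose a set $Q$ of $t$ auxiliary primes whose Frobenius elements converge to $g_1,\dots,g_t$. These primes are trivial.

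Fix $j$. The inflation map $\Sha^2(G_S,U/p^j)\to\Sha^2(G_{S\cup Q_n},U/p^j)$ is dual to the inclusion
\[\Sha^1(G_{S\cup Q_n},U^\vee[p^j])\subseteq\Sha^1(G_S,U^\vee[p^j]).\]
For almost all $n$, a class in the smaller group vanishes at every $g_i$. Its image in $\Sha^1(G_S,U^\vee)$ therefore lies in $I_L$, and is orthogonal to $\delta c$ by (b). Thus $\delta c$ maps to zero in $H^2_Q(U/p^j)$ for every $j$, and hence in $H^2_Q(U)$.

Finally, represent $c$ by a class in $H^1(G_S,U/p^a)$ for some $a$. By the exact sequence
\[H^1_Q(U)\to H^1_Q(U/p^a)\to H^2_Q(U),\]
this class lifts to some $x'\in H^1_Q(U)$. We take $x=p^{-a}x'$.
\end{proof}

\section{Classes associated to Kato's elements}

\textbf{5.1. }Fix a summand $V=V_f(\kappa)$ of $W$.

\begin{defn}
A class $x\in H^1_Q(V)$ is called a \textbf{zeta class} if, for every $a\in F$, we have $\overline{(ax)}_n\in\CZ$ for almost all $n$.
\end{defn}

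The zeta classes form an $F$-subspace, and the notion does not change when $Q$ is enlarged.

Let $\ell$ be an auxiliary prime such that $\phi_\ell$ fixes $\mu_{p^\infty}$, and let $p^{e_n}$ be the exact power of $p$ dividing $\ell_n-1$. Then $e_n\to\infty$. Let
\[\psi_{\ell,n}:\Gal(\BQ(\mu_{\ell_n})/\BQ)\to\BZ/p^{e_n}\]
be the character which takes the value $1$ on the chosen generator of inertia. In the limit we obtain a character $\psi_\ell:\CG\to\BZ_p$ with $\psi_\ell(\sigma_\ell)=1$.

At a trivial prime the Euler factor in (\ref{norm}) tends to $(1-t)^2$, which vanishes at $t=1$. To keep Kato's elements from vanishing, we need two further primes.

\begin{lem}\label{extra}
Let $q,q'$ be distinct trivial primes. There are auxiliary primes $r,r'$, distinct from each other and from $q,q'$, which satisfy the hypothesis of Lemma~\ref{duality}(2) and for which
\[\psi_r(\phi_q),\ \psi_{r'}(\phi_{q'})\in\BZ_p^\times,\qquad\psi_r(\phi_{q'})=\psi_{r'}(\phi_q)=0.\]
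\end{lem}
\begin{proof}
The normal subgroup $G_k$ acts on $V$ semisimply and with determinant one. If all its elements had the eigenvalue $1$, they would all be unipotent, and so $G_k$ would act trivially. This contradicts the absolute irreducibility of $V$. Hence some $\tau\in G_k$ has no eigenvalue $1$.

The field $\Omega_n=\BQ(B[p^n],\mu_{p^n})$ is unramified at $q_n$ and $q'_n$. So adjoining to it the $p^n$-th roots of $q_n$ and $q'_n$ gives an extension with group $(\BZ/p^n)^2$. By the Chebotarev density theorem, there is a prime $r_n$ with Frobenius element $\tau$ on $\Omega_n$, modulo which $q_n$ is not a $p$-th power and $q'_n$ is a $p^n$-th power. This gives $r$, and $r'$ is obtained by symmetry.
\end{proof}

Put $P=\{q,q',r,r'\}$. For $a=(a_\ell)\in\BZ_p^P$ put $\psi_a=\sum_{\ell\in P}a_\ell\psi_\ell$.

\begin{prop}\label{leading}
There is a non-zero homogeneous polynomial $\zeta(a)$ whose coefficients are zeta classes in $H^1_{\{q,q'\}}(V)$, and such that for every $a\in\BZ_p^P$ the class $x=\zeta(a)$ satisfies
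\begin{align}\label{local}
\psi_a(\phi_\ell)\cdot x(\sigma_\ell)=\psi_a(\sigma_\ell)\cdot x(\phi_\ell)\qquad\text{for }\ell=q,q'.
\end{align}
\end{prop}
\begin{proof}
Take variables $s_\ell$ for $\ell\in P$, and let $\fs$ be the ideal which they generate. Put $\Lambda_j=\CO[s_\ell:\ell\in P]/\fs^{j+1}$ and $m_n=q_nq'_nr_nr'_n$. For given $i$ and $j$, and for almost all $n$, we have a character
\[\Psi_n=\prod_{\ell\in P}(1+s_\ell)^{\psi_{\ell,n}}:\Gal(\BQ(\mu_{m_n})/\BQ)\to(\Lambda_j/p^i)^\times.\]
As $n$ and $i$ vary, the classes $z_{m_n}(\Psi_n)$ define an element of $H^1_P(T_V\otimes\Lambda_j(\Psi))$. Let $Z_j$ be its image in $H^1_P(V_j)$, where $V_j=V\otimes\Lambda_j(\Psi)$. The classes $Z_j$ are compatible as $j$ varies. The module $V_{j-1}$ is filtered by copies of $V$, so it has no invariants. With $V_{-1}=0$, we therefore have exact sequences
\begin{align}\label{graded}
0\to H^1_P(V)\otimes_\CO\fs^j/\fs^{j+1}\to H^1_P(V_j)\to H^1_P(V_{j-1}).
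\end{align}
The same holds after the specializations of the variables made below.

\emph{The class $Z_4$ is not zero.} Set $s_q=s_{q'}=0$. By Lemma~\ref{extra}, the Euler factors at $q$ and $q'$ in (\ref{norm}) then become units times $s_r^2$ and $s_{r'}^2$. Modulo $\fs$, the Euler factors at $r$ and $r'$ both become $\det(1-\tau^{-1}\mid V^*)$, which is not zero. So $Z_4$ specializes to a non-zero multiple of $z\otimes s_r^2s_{r'}^2$. This is not zero by (\ref{graded}).

Let $j$ be the least integer with $Z_j\neq0$. By (\ref{graded}), the class $Z_j$ comes from a unique non-zero element
\[\zeta\in H^1_P(V)\otimes\fs^j/\fs^{j+1}.\]
We regard $\zeta$ as a homogeneous polynomial of degree $j$. By Lemma~\ref{duality}(2), its coefficients lie in $H^1_{\{q,q'\}}(V)$.

\emph{The coefficients of $\zeta$ are zeta classes.} Choose $b$ such that the equality between $p^b\zeta$ and $p^bZ_j$ holds in $H^1_P(T_V\otimes\Lambda_j(\Psi))$. Let $e:\Lambda_j\to\CO$ be the coefficient of a monomial of degree $j$. The map $e$ is $G_k$-equivariant, since each $\Psi_n$ is trivial on $G_k$. Hence, for every $i$ and almost all $n$, the $n$-th component of $e(p^b\zeta)$ modulo $p^i$ has restriction to $G_k$ equal to
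\[p^b\cdot e\big(\res\,z_{m_n}(\Psi_n)\big).\]
The restriction of a corestriction is a sum of conjugates. So this class is the reduction modulo $p^i$ of an $\CO$-linear combination of Galois conjugates of a class $z_{m_np^{i'}}$. As $i$ is arbitrary, Lemma~\ref{transport} shows that $e(\zeta)$ is a zeta class.

\emph{The local relation holds.} Specialize $1+s_\ell$ to $(1+\varepsilon)^{a_\ell}$, where $\varepsilon$ is a single variable. The image of $Z_{j+1}$ vanishes modulo $\varepsilon^j$. So it comes from a class $\tilde x$ with coefficients in $V\otimes(\varepsilon^j)/(\varepsilon^{j+2})$, and $\tilde x$ lifts $x=\zeta(a)$. This module is $V\otimes F[\varepsilon]/(\varepsilon^2)$, twisted by the character $1+\varepsilon\psi_a$.

Let $\ell=q$ or $q'$. Since $\ell_n\to1$ in $\BZ_p$, the tame relation $\phi\sigma\phi^{-1}=\sigma^{\ell_n}$ gives $\tilde x(\phi_\ell\sigma_\ell)=\tilde x(\sigma_\ell\phi_\ell)$ in the limit. That is,
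\[(\phi_\ell-1)\,\tilde x(\sigma_\ell)=(\sigma_\ell-1)\,\tilde x(\phi_\ell).\]
Both $\phi_\ell$ and $\sigma_\ell$ act trivially on $V$, so this is (\ref{local}).
\end{proof}

\textbf{5.2. }We now let the direction $a$ vary. For a trivial prime $q$, Lemma~\ref{duality}(1) allows us to choose an $F$-linear map
\[\xi_q:V\to H^1_{\{q\}}(V)\qquad\text{with}\quad\xi_q(v)(\sigma_q)=v.\]
We put $x_q=\xi_q(z(\phi_q))$.

\begin{cor}\label{three}
For any two distinct trivial primes $q,q'$, the following are zeta classes:
\[z,\qquad x_q,\qquad\xi_q\big(x_{q'}(\phi_q)\big)+\xi_{q'}\big(x_q(\phi_{q'})\big).\]
\end{cor}
\begin{proof}
For $v=(v_q,v_{q'})\in V^2$ put $\xi(v)=\xi_q(v_q)+\xi_{q'}(v_{q'})$. Every class in $H^1_{\{q,q'\}}(V)$ is uniquely of the form $tz+\xi(v)$ with $t\in F$. Its pair of values at $(\sigma_q,\sigma_{q'})$ is $v$. Its pair of values at $(\phi_q,\phi_{q'})$ is $tu+Cv$, where $u=(z(\phi_q),z(\phi_{q'}))$ and $C$ is a fixed endomorphism of $V^2$.

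Let $\beta$ be the endomorphism of $V^2$ which acts on the two factors by the scalars
\[\beta_\ell=\frac{\psi_a(\sigma_\ell)}{\psi_a(\phi_\ell)}=\frac{a_\ell}{\psi_a(\phi_\ell)},\qquad\ell=q,q'.\]
By Lemma~\ref{extra}, the two denominators can be varied independently by changing $a_r$ and $a_{r'}$. So the pairs $(\beta_q,\beta_{q'})$ arising from those $a$ with $\zeta(a)\neq0$ are Zariski dense in the plane.

For $\zeta(a)=tz+\xi(v)$, the relation (\ref{local}) reads $v=\beta(tu+Cv)$. If $\zeta(a)\neq0$ and $1-\beta C$ is invertible, it follows that $t\neq0$, and that
\[z+\xi\big((1-\beta C)^{-1}\beta u\big)=z+\xi(\beta u)+\xi(\beta C\beta u)+\cdots\]
is a zeta class. Thus this rational function of $(\beta_q,\beta_{q'})$ takes values in the space of zeta classes on a Zariski dense set. Hence all its Taylor coefficients at the origin lie in that space. The coefficients of $1$, $\beta_q$ and $\beta_q\beta_{q'}$ are the three classes in the statement.
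\end{proof}

\begin{prop}\label{all}
If $Q$ is a finite set of trivial primes, then every class in $H^1_Q(V)$ is a zeta class.
\end{prop}
\begin{proof}
By Lemma~\ref{duality}(1), the space $H^1_Q(V)$ is spanned by $z$ and the spaces $\xi_q(V)$ for $q\in Q$. The class $z$ is a zeta class by Corollary~\ref{three}. Fix $q\in Q$, and let $V'\subseteq V$ be the subspace of those $v$ for which $\xi_q(v)$ is a zeta class. It contains $z(\phi_q)$ by Corollary~\ref{three}. We must show that $V'=V$.

Suppose not. By Lemma~\ref{duality}(3), there is a class $y\in H^1_{\{q\}}(V^*)$, locally trivial at $S$, such that $y(\sigma_q)$ is non-zero and orthogonal to $V'$. The class $x_q$ is either zero or linearly independent of $z$. In both cases Lemma~\ref{cheb} gives a trivial prime $q'\neq q$ with
\[x_q(\phi_{q'})=0\qquad\text{and}\qquad\langle z(\phi_{q'}),y(\phi_{q'})\rangle\neq0.\]
By the first condition and Corollary~\ref{three}, we have $x_{q'}(\phi_q)\in V'$. So
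\[\langle x_{q'}(\phi_q),y(\sigma_q)\rangle=0.\]
On the other hand $x_{q'}(\sigma_{q'})=z(\phi_{q'})$. By Lemma~\ref{duality}(4), the pairing just displayed is a unit times $\langle z(\phi_{q'}),y(\phi_{q'})\rangle$, which is not zero. This contradiction completes the proof.
\end{proof}

\section{Proof of the main theorem}

\textbf{Proof of Theorem~\ref{main2}: }We have $\CZ\subseteq H^1_\ur(k,A)$ by Lemma~\ref{easy}. Conversely, let $c\in H^1_\ur(k,A)$, and choose $L$, $S$, $Q$ and $x\in H^1_Q(W)$ as in Proposition~\ref{lift}. By Lemma~\ref{transport}, $W$ is a finite direct sum of modules $V=V_f(\kappa)$. Write $x=\sum_Vx_V$ accordingly. Each $x_V$ is a zeta class by Proposition~\ref{all}. So for almost all $n$ we have
\[c=\bar x_n=\sum_V\overline{(x_V)}_n\in\CZ.\]

\textbf{Proof of Theorem~\ref{main}: }By Lemma~\ref{easy} and Theorem~\ref{main2}, we have
\[\CS(Y)=H^1_\ur(k,A)+\CS_0(Y).\]
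The right hand side is contained in $H_\ur(Y)+\CS_0(Y)$, and the opposite inclusion is Lemma~\ref{boundary}.
\\

\textbf{Proof of Corollary~\ref{cor}: }For $w\nmid p$ we have $J(k_w)\otimes\BQ_p/\BZ_p=0$. So the Selmer group is contained in $H^1_\ur(k,A)$, and (1) follows from Theorem~\ref{main}.

For (2), we may treat the primary components separately. An element of $\Sha(J/k)[p^\infty]$ lifts to the Selmer group, so by (1) it is the image of a finite sum of traces $\pi_*\{u,v\}_n$. Choose a congruence cover $Y'$ which is Galois over $Y$ and dominates all the covers in this sum. On $Y'$, each trace becomes a sum of conjugates of $\{u,v\}_n$, and these are again symbols of modular units. The image of $\{u,v\}_n$ in the Brauer group is the class of the cyclic algebra $(u,v)_{p^n}$, which completes the proof.

\end{document}
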